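\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\diff}{{\rm Diff}}
\newcommand{\I}{{\rm I}}
\newcommand{\BG}{B\overline\Gamma}
\newcommand{\oB}{\overline B}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\K}{{\mathfrak K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill$\Box$\medskip}

\title{THE SECOND HOMOLOGY OF DIFFEOMORPHISM GROUPS OF $\R^n$ AND THE GODBILLON--VEY INVARIANT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute $\pi_{n+2}$ of Haefliger's classifying space $\BG_n$ for smooth foliations of codimension $n$ with framed normal bundle. For $n=1$ the Godbillon--Vey invariant maps this group isomorphically onto $\R$, so it is a complete cobordism invariant for transversely oriented codimension one foliations of closed oriented $3$-manifolds. For $n\geq2$ the group vanishes, which proves the Haefliger--Thurston conjecture in codimension two. The proof extends to $2$-cycles the device of repeating a diffeomorphism along an infinite sequence of disjoint sets.

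\noindent{\bf keywords:} diffeomorphism groups, group homology, Haefliger structures, Godbillon--Vey invariant, foliated cobordism
\end{abstract}

\section{Introduction}\label{intro}

Let $G=\diff_c(\R^n)$ be the group of compactly supported diffeomorphisms of $\R^n$. (All diffeomorphisms and foliations are of class $C^\infty$, and homology has integer coefficients.) Let $\oB G$ be the singular complex of $G$ modulo right translations. It is the homotopy fiber of $BG^\delta\to BG$, where $G^\delta$ is $G$ made discrete. Let $\BG_n$ be the classifying space for Haefliger structures of codimension $n$ with framed normal bundle \cite{Hae}. By the Mather--Thurston theorem \cite{Ma2,Th2,Mei}, $\oB G$ has the homology of $\Omega^n\BG_n$. Thurston \cite{Th2} showed that $H_1(\oB G)=0$, so that $\BG_n$ is $(n+1)$-connected and
$$\pi_{n+2}(\BG_n)\cong H_2(\oB G).$$
We determine this group.

\begin{thm}\label{main}
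The Godbillon--Vey homomorphism $\pi_3(\BG_1)\to\R$ is an isomorphism. If $n\geq2$, then $\pi_{n+2}(\BG_n)=0$. In particular $\BG_2$ is $4$-connected.
\end{thm}

Known theorems turn this into statements about foliations and about other diffeomorphism groups.

\begin{cor}\label{appl}
1. Two transversely oriented codimension one foliations of closed oriented $3$-manifolds are cobordant if and only if their Godbillon--Vey numbers are equal.

2. Every field of $3$-planes on a manifold of dimension at least $5$ is homotopic to the tangent field of a foliation.

3. $H_2(B\diff_+(S^1)^\delta)\cong\Z\oplus\R$.

4. If $M$ is a closed manifold of dimension at least $2$, then the map $H_k(B\diff(M)^\delta)\to H_k(B\diff(M))$ is bijective for $k\leq2$ and surjective for $k=3$.
\end{cor}

Thurston \cite{Th1} proved in 1972 that the Godbillon--Vey homomorphism is onto, and its injectivity has been a standing question since then; see Ghys's survey \cite{Gh}. Particular foliations were shown to bound, among them the Reeb foliation by Sergeraert \cite{Se} and foliated bundles over the torus with holonomy in $\diff_c(\R)$ by Tsuboi \cite{Ts1}. The closest general result that I know is Tsuboi's theorem \cite{Ts3} that a foliation with vanishing invariant is cobordant to a limit of null-cobordant ones, within a class of foliations of lower regularity. The Haefliger--Thurston conjecture asserts that $\BG_n$ is $2n$-connected; see Nariman \cite{N1}. The analogous spaces in classes $C^0$ and $C^1$ are contractible, by Mather \cite{Ma1} and Tsuboi \cite{Ts2}, and Nariman \cite{N2} proved the piecewise linear analogue in codimension two. To my knowledge, Thurston's connectivity $n+1$ has not been improved before in class $C^\infty$ for any $n$. Our method does not reach the groups $\pi_k(\BG_n)$ with $n+3\leq k\leq2n$, so it leaves the conjecture open for $n\geq3$.

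The starting point is the construction with which Schweitzer \cite[Section 4]{Sch} determines the normal subgroups of $\diff(\R^n)$, and which goes back to Anderson \cite{And}. If $T$ moves the support of $g$ through a sequence of disjoint sets, then the recursion $\bar g=g\,T\bar gT^{-1}$ defines an infinite product $\bar g$ and exhibits $g$ as a commutator. In \cite{Sch} the sets escape to an end of the manifold. Inside a compact set they accumulate, and $\bar g$ is not smooth. We therefore repeat, in place of a given $2$-cycle $x$, a sequence of rapidly shrinking cycles $x=x_0,x_1,x_2,\dots$ joined by rapidly shrinking homologies. These come from a Nash--Moser iteration, each step of which is a computation in a nilpotent group. The number of simplices of $x_j$ is unbounded, so the cycles must be compressed before they can be multiplied together. This is done with finite versions of the same recursion.

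Several other ingredients are borrowed. Infinite repetition was applied to higher homology in \cite{Ma1,Ts2}. Moving a diffeomorphism into a thin slab is a form of Mather's rolling up \cite{Ma3}. Compression by disjoint conjugates is used in degree one by Burago, Ivanov and Polterovich \cite{BIP}; see also \cite{FRY}. Lemma \ref{lie} is a filtered version of the computation of central extensions of Lie algebras of vector fields, due to Gelfand and Fuks for continuous cocycles (see \cite{Fu}) and to Skryabin \cite{Sk} for arbitrary ones.

Section \ref{results} states three propositions. Section \ref{mainproofs} deduces the theorem from them, and they are proved in Sections \ref{sequences} and \ref{shrinking}.

\section{Definitions and Results}\label{results}

We write $\|u\|_r$ for the $C^r$ norm of a map defined on $\R^n$ or on a fixed cube. For $g\in G$, $\|g\|_r$ means $\|g-\I\|_r$, where $\I$ is the identity map. The letters $C,C_r$ denote constants that may change from line to line. We use the interpolation inequality
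\begin{equation}\label{interp}
\|u\|_r\leq C_{r,l}\|u\|_0^{1-1/l}\|u\|_{lr}^{1/l}.
\end{equation}
There is also $c_0>0$ such that, with constants independent of $k$,
\begin{equation}\label{prod}
\|(g_1\cdots g_k)^{\pm1}\|_r\leq C_r\sum_i\|g_i\|_r\qquad\text{if } r\geq2 \text{ and } \sum_i\|g_i\|_2\leq c_0 .
\end{equation}
Indeed, for $f,g$ that are $C^1$ close to $\I$, the chain rule and interpolation give $\|g^{-1}\|_r\leq C_r\|g\|_r$ and
$$\|fg\|_r\leq\|f\|_r+\|g\|_r+C_r(\|f\|_1\|g\|_r+\|f\|_r\|g\|_1),$$
and one iterates this, first for $r=1$ and then for general $r$.

Chains of a group are finite chains of its normalized bar complex. The {\em entries} of a simplex $[g_1|\cdots|g_q]$ are the products $g_ig_{i+1}\cdots g_k$. The {\em mass} of a chain is the sum of the absolute values of its coefficients. A chain of $G$ is {\em small} if its entries satisfy $\|g\|_1\leq1/(2n)$. For a small simplex, the convex combinations of $g_1\cdots g_q,\ g_2\cdots g_q,\dots,g_q,\ \I$ are diffeomorphisms and form an {\em affine simplex} of $\oB G$. Right translations preserve convex combinations, so this defines a chain map. Thus a small cycle $x$ has a class $[x]\in H_*(\oB G)$, which is zero if $x$ bounds a small chain.

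\begin{lem}\label{small}
1. For each $r$, every class in $H_2(\oB G)$ is represented by cycles whose entries are supported in $[-1,1]^n$ and are arbitrarily $C^r$ close to $\I$.

2. Two small cycles that are conjugate by an orientation preserving affine map have the same class. The same holds for conjugation by a given $h$ in the identity component of $G$, if the entries are sufficiently $C^1$ close to $\I$.

3. Let $U_1,\dots,U_k\subset\R^n$ be disjoint open sets diffeomorphic to $\R^n$. The class of a small $2$-cycle of the subgroup $\prod_i\diff_c(U_i)$ is the sum of the classes of its $k$ projections.
\end{lem}

\noindent{\bf Proof.} Barycentric subdivision commutes with right translations, so it acts on the chains of $\oB G$. After enough subdivisions, $\sigma(t)\sigma(t')^{-1}$ is $C^r$ close to $\I$ for each simplex $\sigma$ of a given cycle. The linear homotopy from such a simplex to the affine simplex with the same vertices commutes with faces and right translations. Conjugation by $h$ acts on $\oB G$ as left translation, which is homotopic to the identity. An orientation preserving affine map agrees with some such $h$ on any compact set, and conjugation by it preserves affine simplices. These remarks prove (1) and (2). Part (3) is the K\"unneth formula, since $H_1(\oB\diff_c(U_i))=0$. \qed

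When $n=1$ the group $G$ is contractible and $\oB G\simeq BG^\delta$. By Thurston's formula (see \cite{Bo,Gh}), the Godbillon--Vey homomorphism on $H_2(\oB G)$ is a non-zero multiple of evaluation of the cocycle
$$\beta(f,g)=\int_\R\log(f'\circ g)\;d\log g' .$$

The first proposition contains all the analysis.

\begin{prop}\label{shrink}
There are integers $r_0,m,l$ and positive constants $\eps_0,c,C_r$ with the following properties.

1. Let $g$ be supported in $[-1,1]^n$, with $\eps=\|g\|_{r_0}\leq\eps_0$. Then there are diffeomorphisms supported in $[-2,2]^n$ such that $g_0=g$ and
$$g_k=[a_{k1},b_{k1}]\cdots[a_{km},b_{km}]\,g_{k+1}\qquad(k\geq0),$$
and the $C^r$ norms of $a_{ki},b_{ki},g_{k+1}$ are at most $C_r\eps^{c2^k}(1+\|g\|_{lr})$ for all $r$.

2. Let $x$ be a $2$-cycle whose entries satisfy the hypotheses of (1). If $n=1$, suppose that $\beta(x)=0$. Then there are $2$-cycles $x_j$ and $3$-chains $y_j$ with
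$$x_0=x,\qquad\partial y_j=x_j-x_{j+1}.$$
Their masses are $e^{O(j^2)}$, and their entries are supported in $[-2,2]^n$ and have $C^r$ norms $O(\exp(-c2^j))$ for each $r$.
\end{prop}

An {\em index set} is a set $J$ in which each element has a {\em level} $j\in{\mathbb N}\cup\{\infty\}$. We denote the part of level $j$ by $J_j$. Let $\cN(J)$ be the group of families $(g_i)_{i\in J}$ in $G$ that have supports in a common compact set, are trivial on $J_\infty$, and satisfy
$$\sup_{i\in J_j}\|g_i\|_r=O(\exp(-j^k))\quad\text{as } j\to\infty,\text{ for all } r,k .$$
Two families are identified if they agree at all sufficiently high levels. A map $J'\to J$ that does not decrease levels induces a pull-back homomorphism $\cN(J)\to\cN(J')$.

\begin{prop}\label{perfect}
The group $\cN(J)$ is perfect.
\end{prop}

Let $\cS$ be the group of sequences $(g_j)$ in $G$ with supports in a common compact set and $\|g_j\|_r=O(j^{-k})$ for all $r,k$. Again we identify sequences that agree for large $j$. A chain $X$ of $\cS$ gives chains $X_j$ of $G$ for large $j$, of bounded mass. The shift $(g_j)\mapsto(g_{j+1})$ carries $X$ to a chain that we call $X^+$.

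\begin{prop}\label{compress}
Let $x_j,y_j$ be as in Proposition \ref{shrink}(2). There is a $2$-cycle $X$ of $\cS$ that is homologous to $X^+$ and satisfies $[X_j]=[x_j]$ in $H_2(\oB G)$ for all large $j$.
\end{prop}

Finally, let $T$ be the time one map of a compactly supported vector field that equals $(3-x_1)^2\partial_1$ on $[-2,3]\times[-2,2]^{n-1}$. On this set $T$ adds $1$ to $1/(3-x_1)$ and preserves the other coordinates. Hence the images $T^k([-2,2]^n)$, $k\geq0$, lie in disjoint slabs, and the derivatives of $T^k$ on the cube and of its inverse on the image grow polynomially in $k$. If $g$ is supported in $[-2,2]^n$ and $\|g\|_r\leq1$, it follows that
\begin{equation}\label{Tk}
\|T^kgT^{-k}\|_r\leq C_r(1+k)^{C_r}\|g\|_r .
\end{equation}
So $\prod_kT^kg_kT^{-k}$ belongs to $G$ whenever the $g_k$ are supported in $[-2,2]^n$ and tend to $\I$ faster than any power of $k$ in every $C^r$ norm. This product is a homomorphism as a function of the sequence $(g_k)$.

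\section{Proofs of the results on classifying spaces}\label{mainproofs}

Here we assume Propositions \ref{shrink} and \ref{compress}.

\medskip
\noindent{\bf Proof of Theorem \ref{main}.} Consider a class in $H_2(\oB G)$, on which $\beta$ vanishes if $n=1$. Since the Godbillon--Vey homomorphism is onto \cite{Th1}, it is enough to show that this class is zero. Represent it by a cycle $x$ to which Proposition \ref{shrink}(2) applies. All the chains $x_j,y_j$ are small, provided $\eps_0$ is small enough; see (\ref{final}) below. Hence $[x]=[x_j]$ for every $j$.

Take $X$ from Proposition \ref{compress}, and a $3$-chain $Y$ of $\cS$ with $\partial Y=X-X^+$. After conjugating by a homothety, we may assume that all their entries are supported in $[-2,2]^n$. The equations $\partial X=0$ and $\partial Y=X-X^+$ involve finitely many relations among finitely many sequences. For large $k$ they therefore hold in the chain complex of the group of actual sequences $(g_j)_{j\geq k}$. Apply the homomorphism
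$$\Psi_k(g)=\prod_{j\geq k}T^jg_jT^{-j}.$$
By (\ref{Tk}) the entries of the resulting chains tend to $\I$ as $k\to\infty$. So for large $k$ we have $[\Psi_kX]=[\Psi_kX^+]$. Conjugation by $T$ carries $\Psi_kX^+$ to $\Psi_{k+1}X$, and Lemma \ref{small}(2) gives
$$[\Psi_kX]=[\Psi_{k+1}X].$$
On the other hand, a hyperplane separates the support of the first factor of $\Psi_k$ from the supports of the others. Lemma \ref{small}(3) gives
$$[\Psi_kX]=[T^kX_kT^{-k}]+[\Psi_{k+1}X].$$
By (\ref{Tk}) the entries of all the cycles $T^iX_kT^{-i}$, $0\leq i\leq k$, are uniformly close to $\I$ for large $k$, so these cycles have the same class. Thus $0=[X_k]=[x_k]=[x]$. \qed

\noindent{\bf Proof of Corollary \ref{appl}.} 1. By Thurston's existence theorem \cite{Th4} the cobordism group is $H_3(\BG_1)$ (see \cite{Gh}), which equals $\pi_3(\BG_1)$.

2. A plane field of codimension $n\geq2$ is homotopic to a foliation if its normal bundle is that of a Haefliger structure \cite{Th3}. The obstructions lie in the groups $H^{k+1}(M;\pi_k(\BG_n))$, with local coefficients, and these all vanish when $\dim M=n+3$.

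3. Let $\tilde D$ be the universal cover of $D=\diff_+(S^1)$. It is contractible, so $B\tilde D^\delta\simeq\oB D$. By the Mather--Thurston theorem this space has the homology of the free loop space of $\BG_1$, so its $H_1$ is $0$ and its $H_2$ is $\R$. The Gysin sequence of the extension $\Z\to\tilde D\to D$ becomes $0\to\R\to H_2(BD^\delta)\to\Z\to0$.

4. The homotopy fiber $\oB\diff(M)$ has the homology of the space of sections of a bundle over $M$ with fiber $\BG_n$, where $n=\dim M$ \cite{Th2}. That space is $2$-connected, and the Serre spectral sequence gives the result. \qed

\section{Proofs of the results on sequences of diffeomorphisms}\label{sequences}

This section uses Proposition \ref{shrink}, but nothing from Section \ref{mainproofs}.

\medskip
\noindent{\bf Proof of Proposition \ref{perfect}.} Write $\equiv$ for equality in the abelianization of $\cN(J)$. We first show that $TFT^{-1}\equiv F$ for every $F\in\cN(J)$.

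Choose $k(j)\to\infty$ so slowly that $\|F_i\|_{k(j)}\leq\exp(-j^{k(j)+1})$ for $i\in J_j$ and large $j$. Put $\tau=\tau_j=\exp(-j^{k(j)})$. Then $\|F\|_r=O(\tau^k)$ for all $r,k$. Let $\varphi$ be a smooth function of period $1$ that is $0$ near $\Z$ and $1$ near $\Z+\frac12$, and set
$$F'=\I+\varphi(x_1/\tau)(F-\I),\qquad F''=(F')^{-1}F .$$
These families obey the same estimates as $F$. The first is the identity near the hyperplanes $x_1\in\tau\Z$, and the second near the hyperplanes $x_1\in\tau(\Z+\frac12)$.

Suppose that the supports of $F$ and $T$ lie in $(-\rho,\rho)^n$. Let $t\in\cN(J)$ be the time $\tau$ map of a fixed compactly supported vector field equal to $\partial_1$ on $[-3\rho,3\rho]^n$. Write $F'=\prod_{|k|\leq N}f_k$, where $N=\lceil2\rho/\tau\rceil$ and $f_k$ is supported in the slab $k\tau<x_1<(k+1)\tau$. Define
$$h_{-N-1}=\I,\qquad h_k=f_k\,th_{k-1}t^{-1},\qquad h=\prod_{|k|\leq N}h_k .$$
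Each $h_k$ is supported in the $k$th slab and is a product of $O(1/\tau)$ translates of the $f$'s. So $h$ and $h_N$ belong to $\cN(J)$, by (\ref{prod}). Slab by slab we have
$$F'\,tht^{-1}=h\,th_Nt^{-1}.$$
Hence $F'\equiv h_N$, and $h_N$ commutes with $T$. The same argument applies to $F''$. Conjugation by $T$ is an automorphism of $\cN(J)$, so $TFT^{-1}\equiv F$.

Now let $g\in\cN(J)$. After a homothety we may apply Proposition \ref{shrink}(1) to each member of high level. Form
$$\bar g=\prod_{k\geq0}T^kg_kT^{-k},\qquad F=\prod_{k\geq0}T^kg_{k+1}T^{-k},$$
and form $\bar a_i,\bar b_i$ in the same way from the $a_{ki},b_{ki}$. By (\ref{Tk}) these families belong to $\cN(J)$. They satisfy
$$\bar g=[\bar a_1,\bar b_1]\cdots[\bar a_m,\bar b_m]\,F,\qquad\bar g=g\,TFT^{-1}.$$
Therefore $F\equiv\bar g\equiv gF$, and $g\equiv1$. \qed

\noindent{\bf Proof of Proposition \ref{compress}.} For $q=1,2,3$, let $J^q$ be the set of $q$-simplices that occur in some $x_j$ or $y_j$, either as terms or as iterated faces. The level of a simplex is the supremum of those $j$. It can be infinite only if all entries are trivial. The face maps $d_i$ do not decrease levels, and the members of $J^q$ together form one simplex $\sigma_q$ of the group $\cN(J^q)$.

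By Proposition \ref{perfect} there is a $2$-chain $D$ of $\cN(J^1)$ with $\partial D=\sigma_1$. Put
$$P=\sigma_2-\sum_i(-1)^id_i^*D .$$
This is a $2$-cycle of $\cN(J^2)$, and
\begin{equation}\label{dP}
\sum_i(-1)^id_i^*P=\partial\sigma_3 .
\end{equation}
Using Proposition \ref{perfect} again, write each entry of $P$ as a product of commutators. Choose $R\geq2$ so that all the factors are supported in $[-R,R]^n$.

A {\em placement} of an index set $J$ with $J_\infty=\emptyset$ is a family of maps
$$\theta_i(x)=(\lambda_ix_1+\mu_i,x_2,\dots,x_n)$$
with the following properties, for some $k$ and all large $j$: we have $\exp(-j^k)\leq\lambda_i\leq1$ on $J_j$, and the intervals $\lambda_i[-R,R]+\mu_i$, $i\in J_j$, are disjoint and lie in $[-2,2]$. The formula
$$\Pi_\theta(g)_j=\prod_{i\in J_j}\theta_ig_i\theta_i^{-1}$$
defines a homomorphism into $\cS$ from the subgroup of $\cN(J)$ supported in $[-R,R]^n$. If $J$ comes with a map to $J^2$ that does not decrease levels, let $\langle J,\theta\rangle\in H_2(\cS)$ be the class obtained by pulling back $P$ and applying $\Pi_\theta$. These classes obey two rules.

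\medskip
(A) {\em If $J=J'\sqcup J''$, then $\langle J,\theta\rangle=\langle J',\theta\rangle+\langle J'',\theta\rangle$.}

Let $\Gamma'$ and $\Gamma''$ be the groups generated by the entries of the pull-backs of $P$ to $J'$ and $J''$. By the K\"unneth formula for $\Gamma'\times\Gamma''$, the difference of the two sides comes from $H_1(\Gamma')\otimes H_1(\Gamma'')$. By the choice of $R$, $H_1(\Gamma')$ maps to zero in the subgroup of $\cN(J')$ supported in $[-R,R]^n$. So the difference vanishes.

\medskip
(B) {\em Let $t=t_j$ be affine maps of the coordinate $x_1$ that tend to the identity faster than any power of $j$. Let $n_i\geq0$ be integers such that the maps $t^k\theta_i$, $0\leq k\leq n_i$, form a placement of the set of pairs $(i,k)$. Then $\langle J,(\theta_i)\rangle=\langle J,(t^{n_i}\theta_i)\rangle$.}

Here $(i,k)$ has the same level and the same image in $J^2$ as $i$. By (A) we may assume that all $n_i$ are positive. Cut off outside a large cube, $t$ is an element of $\cS$. Conjugation by it carries the cycle formed from the pairs with $0\leq k<n_i$ to the cycle formed from the pairs with $0<k\leq n_i$. These cycles are therefore homologous, and (A) lets us cancel the pairs with $0<k<n_i$.

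\medskip
Put $M=M_j=2^{j^3}$ and $w_j=M^{-3}$. Suppose that $|J_j|=e^{O(j^2)}$. For large $j$ choose injections $\alpha:J_j\to\{0,\dots,M-1\}$, and use the placement
\begin{equation}\label{slots}
x_1\mapsto w_j\Big(\alpha(i)+\frac{x_1}{3R}\Big).
\end{equation}
The resulting class $S(J)$ does not depend on $\alpha$. To see this, fix another choice $\alpha'$. Rule (B) for the translation by $Mw_j$ replaces $\alpha$ in (\ref{slots}) by $\alpha+M\alpha'$. Rule (B) for the translation by $-w_j$ then replaces it by $M\alpha'$. The intermediate intervals are disjoint, in the first case because $\alpha$ is injective and in the second because $\alpha'$ is.

We also obtain $S(J)$ if we use $w_{j+1}$ in place of $w_j$ in (\ref{slots}). Indeed, let $\lambda=w_{j+1}/w_j$, so that $1\leq\log(1/\lambda)=O(j^2)$. The intervals of (\ref{slots}) lie in $[-M^{-2},M^{-2}]$. Apply $M$ times the homothety with center $1$ and ratio $\lambda^{1/M}$, and then $M$ times the translation by $-(1-\lambda)/M$. The composite is $x_1\mapsto\lambda x_1$. Both $1-\lambda^{1/M}$ and $(1-\lambda)/M$ lie between $1/(2M)$ and $O(j^2/M)$. So in each stage the successive images of $[-M^{-2},M^{-2}]$ are disjoint, and (B) applies.

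Now let $(z_j)$ be a sequence of $2$-chains of mass $e^{O(j^2)}$, with $z_j$ made of simplices of $J^2$ of level at least $j$. List the positive and the negative terms of $z_j$, with multiplicity, as the parts of level $j$ of two index sets $J'$ and $J''$. Put $S(z)=S(J')-S(J'')$. By (A) and the independence of $\alpha$, inserting cancelling pairs of terms does not change $S(z)$. Neither does inserting degenerate simplices, since $P$ restricts to zero on the set of simplices $[1|g]$ and on the set of simplices $[g|1]$. Thus $S$ is additive in $z$. We can compute $S((\partial y_j))$ by using one placement for all four faces, and (\ref{dP}) shows that it is zero. Hence
$$S((x_j))=S((x_{j+1})).$$

Let $X$ be the cycle that defines the left side, with the terms numbered consecutively from $0$. Then $X^+$ is the cycle that defines the right side, except that it uses the widths $w_{j+1}$. So $X$ and $X^+$ are homologous.

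Finally, write $x_j=\sum\pm\sigma$, and let $P(\sigma)$ be the value of $P$ at $\sigma\in J^2$. For large $j$, parts (2) and (3) of Lemma \ref{small} give $[X_j]=\sum\pm[P(\sigma)]$. The terms coming from $D$ cancel in $\sum\pm P(\sigma)$ because $\partial x_j=0$. So $[X_j]=[x_j]$. \qed

\section{Proof of the result on shrinking cycles}\label{shrinking}

This section is independent of Sections \ref{mainproofs} and \ref{sequences}. When $n=1$, we now let $G$ denote the central extension $\diff_c(\R)\times\R$ with product
$$(f,s)(g,t)=(fg,\ s+t+\beta(f,g))$$
and norms $\|(g,t)\|_r=\|g\|_r+|t|$. Near the identity $|\beta(f,g)|\leq C\|f\|_1\|g\|_2$, so (\ref{prod}) remains true. The {\em coordinate} of an element of $G$ is the vector field $g-\I$, together with the number $t$ if $n=1$. Conditions on supports concern only the vector field.

To obtain uniform estimates, we treat all possible inputs of one step of the iteration as a single family. A {\em parameter} is a triple $p=(\eps,R,A)$, where $0<\eps<1$, $1\leq R\leq2$, and $A$ is a sequence $1\leq A_0\leq A_1\leq\cdots$. Put
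$$L=\log(1/\eps),\qquad K_C=[-R-C/L,\ R+C/L]^n,$$
and let $\cP_s$ be the set of parameters with $\eps\leq1/s$ and $A_s\leq2$. We consider families indexed by a set equipped with a map to the set of parameters. A statement holds {\em eventually} if it holds over some $\cP_s$. Families that agree eventually are identified.

A family $u$ of smooth maps on $[-3,3]^n$, or of numbers, is {\em controlled} if there are constants $s,B,C_r$ such that over $\cP_s$
$$\|u\|_r\leq C_r\eps^{-B}A_{r+B}\quad\text{for all } r .$$
It is {\em tame} if this holds with $A_r$ in place of $A_{r+B}$. It has {\em order} $\geq a$ if it is controlled and, for each $a'<a$, eventually $\|u\|_0\leq\eps^{a'}$. By (\ref{interp}) we then have $\|u\|_r\leq\eps^{a'}$ eventually, for each $r$ and $a'<a$. So differentiation preserves orders, and orders add under multiplication.

For $a>0$, let $\g^a_C$ be the space of families of coordinates of order $\geq a$ supported in $K_C$, and let $\g^a=\bigcup_C\g^a_C$. We regard these as Lie algebras {\em over $\Q$}. The bracket is that of vector fields, with central component $\int uv'''$ when $n=1$. Let $G^a_C$ and $G^a$ be the corresponding sets of families in $G$, and let $H^a\subset G^a$ consist of the tame families. They are groups by (\ref{prod}).

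Recall that the Malcev correspondence is an equivalence between uniquely divisible nilpotent groups and nilpotent Lie algebras over $\Q$, under which commutator subgroups correspond to commutator subalgebras \cite{La}. The reduced integral homology groups of such a group are $\Q$-vector spaces \cite{HMR}.

\begin{lem}\label{nilp}
Let $0<a<b$. Then $G^b$ is normal in $G^a$, and $G^a/G^b=H^a/H^b$. This quotient is a uniquely divisible nilpotent group with Lie algebra $\g^a/\g^b$, and in it the coordinate of $g^t$ is a polynomial in $t\in\Q$. Likewise $G^a_C/G^b_C$ has Lie algebra $\g^a_C/\g^b_C$. These identifications are compatible with changes of $a,b,C$.
\end{lem}

\noindent{\bf Proof.} By Taylor's formula the coordinate of $(\I+u)\circ(\I+v)$, modulo order $b$, is a finite sum
$$u+v+Du\cdot v+\tfrac12D^2u(v,v)+\cdots .$$
When $n=1$, $\beta$ has a similar expansion that begins with $\int u'v''$. The terms are given by multilinear maps that add orders. So the coordinate map is a homomorphism, with kernel $G^b$, from $G^a$ onto the space $\g^a/\g^b$ equipped with a polynomial group law. The images of the $\g^{ka}$ form a finite central series whose quotients are $\Q$-vector spaces. Thus the group is nilpotent and uniquely divisible.

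Induction along this series shows that $g^t$ is polynomial in $t$, first for integers and hence for rationals. Let $\ell(g)$ be the coefficient of $t$. The map $\ell$ is bijective, since it induces the identity on each quotient of the series. In the Malcev correspondence, the $t$th powers of the sum and of the bracket of $f$ and $g$ are $f^tg^t$ and a commutator, up to higher terms. Precisely,
$$(f+g)^t=f^tg^t\prod_ic_i^{\,p_i(t)},\qquad [f,g]_{\rm Lie}^{\,t^2}=[f^t,g^t]\prod_ic_i^{\,q_i(t)},$$
where the $c_i$ are iterated commutators of $f,g$, and $p_i,q_i$ are polynomials divisible by $t^2,t^3$ respectively. Comparing lowest coefficients, we see that $\ell$ is additive and carries the bracket to the antisymmetrization of the bilinear term of the group law. That is $-[u,v]$, with central component $-2\int uv'''$ if $n=1$. Multiplying vector fields by $-1$ and central components by $-\frac12$ gives our bracket. The argument for $G^a_C$ is identical.

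It remains to see that $H^a$ maps onto $G^a/G^b$. Convolve a controlled family $u$, at scale $\eps$, with a compactly supported kernel of integral $1$ whose moments of degrees $1,\dots,k-1$ vanish. Putting $B$ derivatives on the kernel shows that the result is tame. It differs from $u$ by at most $C\eps^k\|u\|_k$, and the support grows by $O(\eps)$. Take $k\geq b$. \qed

\begin{lem}\label{lie}
1. $\g^{2a}\subset[\g^a,\g^a]$ for all $a>0$.

2. For each $C$, every $\Q$-valued $2$-cocycle on $\g^{1/60}/\g^6$ pulls back to a coboundary on $\g^{1/2}_C/\g^7_C$.
\end{lem}

\noindent{\bf Proof.} Fix $C$. Let $\chi$ be a cut-off function equal to $1$ near $K_C$ and supported in $K_{C+1}$, with $\|\chi\|_r\leq C_rL^r$. It has order $\geq0$. Let $V^a$ be the space of vector fields of order $\geq a$ supported in $K_C$. Let $\mathfrak t$ be the $\Q$-span of the $\partial_i$, and let $\mathfrak a=\mathfrak t+\Q E$, where $E=\sum x_i\partial_i$.

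The Poincar\'e lemma for forms supported in a cube is proved by integrating in one variable at a time and multiplying by fixed bump functions. These operations preserve orders. Hence $H_1(\mathfrak t;V^a)=0$, and integration identifies $H_0(\mathfrak t;V^a)$ with the space of constant vectors of order $\geq a$. Since $\int[u,E]=(n+1)\int u$, the field $E$ acts invertibly on this space. The Hochschild--Serre sequence gives
\begin{equation}\label{aff}
H_0(\mathfrak a;V^a)=H_1(\mathfrak a;V^a)=0 .
\end{equation}

In particular, each element of $V^{2a}$ is a sum of brackets $[u,Y]=[\eps^{-a}u,\eps^a\chi Y]$ with $u\in V^{2a}$ and $Y\in\mathfrak a$. When $n=1$ these brackets have central component zero, and any central component of order $\geq2a$ can be obtained from one further bracket with $Y=x^3\partial$. As $C$ is arbitrary, this proves (1).

For (2), lift the cocycle to a cocycle $\omega$ on $\g^{1/60}$. The cocycle identity shows that $\omega$ vanishes on a pair consisting of a central element and a bracket. By (1), its restriction to $\g^{1/30}$ therefore depends only on the vector fields. We regard it as a linear form on tensors of such fields. All tensor products are over $\Q$.

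\medskip
{\em Step 1: $\omega$ is a differential expression of order at most three.} Let $\cO$ be the ring of families of functions of order $\geq0$, with no condition on supports. Let $\K_k\subset\cO\otimes\cO$ be the ideal of sums $\sum f\otimes g$ such that $\sum f\,\partial^\alpha g=0$ for all $|\alpha|\leq k$. By the Leibniz rule, $\K_k$ is invariant under exchange of the factors, and differentiation of either factor maps $\K_k$ to $\K_{k-1}$. With $t_i=1\otimes x_i-x_i\otimes1$, we have
\begin{equation}\label{taylor}
f\otimes g\equiv\sum_{|\alpha|\leq k}(f\partial^\alpha g\otimes1)\,t^\alpha/\alpha!\pmod{\K_k}.
\end{equation}
In particular $\K_0=\K_1+(t_1,\dots,t_n)$. Also $t_i^2\in\K_1$, and the bracket of vector fields vanishes on $\K_1\cdot(X\otimes Y)$.

Put $\delta=\eps^{1/30}$ and $e=\delta\chi$. Let $W_k$ be the space of fields $e^kY$, where $Y$ has coefficients in $\cO$. Take $\kappa=\sum f\otimes g$ and $\kappa'=\sum f'\otimes g'$ in $\K_1$, and $X,Y,Z\in W_1$. Apply the cocycle identity to $fX,\ f'Y,\ gg'Z$ and sum. The two terms in which $Z$ stands inside the bracket vanish. What remains is
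\begin{equation}\label{jac}
\omega\Big(\kappa\kappa'([X,Y]\otimes Z)+\kappa\,(X\kappa')(Y\otimes Z)-\kappa'(Y\kappa)(X\otimes Z)\Big)=0,
\end{equation}
where in $X\kappa'$ and $Y\kappa$ the field differentiates the first factor.

Write (\ref{jac}) for $(x_iX,Y)$ and for $(X,x_iY)$, and subtract. The last two terms cancel. For $X=e\partial_i$ and $Y=e\varphi\partial_i$ with $\varphi\in\cO$, we have $[x_iX,Y]-[X,x_iY]=-2e^2\varphi\partial_i$. So $\omega$ vanishes on $\K_1^2(W_2\otimes W_1)$.

Next take $\kappa\in\K_2$, $\kappa'=t_i^2$, $X=e^2\partial_i$ and $Y\in W_2$ in (\ref{jac}). The first and third terms contribute zero, by what we have just shown. The second is $-2t_i\kappa(e^2Y\otimes Z)$. It follows that
\begin{equation}\label{k0k2}
\omega\big(\K_0\K_2(W_4\otimes W_1)\big)=0 .
\end{equation}

Finally let $z\in\K_3(W_4\otimes W_4)$. Its bracket is zero, so the cocycle identity gives $\omega({\mathcal L}_Yz)=0$ for $Y\in W_1$, where ${\mathcal L}_Y={\rm ad}_Y\otimes1+1\otimes{\rm ad}_Y$. The same applies to $(x_i\otimes1)z$. For $Y_i=e\partial_i$, a direct calculation gives
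\begin{multline*}
\sum_i\Big({\mathcal L}_{x_iY_i}z-{\mathcal L}_{Y_i}\big((x_i\otimes1)z\big)\Big)\\
=-(n+2)(e\otimes1)z-(1\otimes e-e\otimes1)z+\sum_it_i\,(1\otimes{\rm ad}_{Y_i})z .
\end{multline*}
By (\ref{k0k2}), $\omega$ vanishes on the last two terms. So it vanishes on $(e\otimes1)z$, and hence on $\K_3(W_5\otimes W_5)$. Now (\ref{taylor}) yields
\begin{equation}\label{diffop}
\omega(u,v)=\sum_{i,k,\,|\alpha|\leq3}\lambda_{ik\alpha}(u_i\,\partial^\alpha v_k)\qquad(u\in V^{1/6},\ v\in W_5),
\end{equation}
where
$$\lambda_{ik\alpha}(\varphi)=\omega\big((\delta^{-10}\varphi\otimes1)\,t^\alpha(e^5\partial_i\otimes e^5\partial_k)\big)/\alpha! .$$
These forms are defined and $\Q$-linear on functions of order $\geq1/3$ supported in $K_C$. They vanish on those of order $\geq7$.

\medskip
{\em Step 2: normalization.} Let $V=V^{1/2}$. Use (\ref{diffop}) to define $\omega(u,Y)$ for $u\in V$ and any field $Y$ with coefficients in $\cO$. The cocycle identity for $\delta^{-10}u,\ e^5Y,\ e^5Z$ becomes
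\begin{equation}\label{ext}
\omega([u,Y],Z)-\omega([u,Z],Y)-\omega(u,[Y,Z])=0 .
\end{equation}
By (\ref{aff}) and (\ref{ext}), there is a linear form $\phi$ on $V$ with $\omega(u,Y)=\phi([u,Y])$ for $Y\in\mathfrak a$. It vanishes on $V^7$, since $V^7=[V^7,\mathfrak a]$.

The form $\omega'(u,Y)=\omega(u,Y)-\phi([u,Y])$ satisfies (\ref{ext}). It also has the shape (\ref{diffop}), say with coefficients $\lambda'_{ik\alpha}$, because $Y_k\partial_ku_i=\partial_k(u_iY_k)-u_i\partial_kY_k$. Since $\omega'$ vanishes on $V\times\mathfrak a$,
$$\omega'([u,Z],Y)+\omega'(u,[Y,Z])=0\qquad(Z\in\mathfrak a).$$
Suppose that all $\lambda'_{ik\alpha}$ with $|\alpha|<d$ vanish, and take $Y=x^\alpha\partial_k$ with $|\alpha|=d$. The choices $Z=\partial_1,\dots,\partial_n$ show that $\lambda'_{ik\alpha}(\varphi)$ depends only on $\int\varphi$. The choice $Z=E$ then gives $(n+2-d)\lambda'_{ik\alpha}=0$, because $[Y,E]=(1-d)Y$.

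Only $d\leq3$ occurs. So for $n\geq2$ induction on $d$ gives $\omega'=0$, and $\phi$ is the required primitive. For $n=1$ it gives $\omega'(u,v)=\mu(\int uv''')$, where $\mu$ is linear on numbers of order $\geq1/2$ and vanishes on those of order $\geq7$. Then $(u,t)\mapsto\phi(u)+\mu(t)$ is a primitive. \qed

The next lemma is one step of the iteration. For a parameter $p$, let $S(p)$ be the set of $g\in G$ supported in $[-R,R]^n$ with $\|g\|_0\leq\eps$ and $\|g\|_r\leq A_r$ for all $r$.

\begin{lem}\label{step}
There are constants $s,m,B,C,C_r$ such that the following holds for every $p\in\cP_s$.

1. Each $g\in S(p)$ can be written $g=[a_1,b_1]\cdots[a_m,b_m]\,g'$.

2. Each $2$-cycle $x$ with entries in $S(p)$ can be written $x=\partial y+x'$, where the masses of $y$ and $x'$ are at most $CL$ times the mass of $x$.

The elements $a_i,b_i,g'$ and the entries of $y,x'$ are supported in $K_C$. Their $C^0$ norms are at most $\eps^{1/61}$, and their $C^r$ norms are at most $C_r\eps^{-B}A_r$. The $C^0$ norms of $g'$ and of the entries of $x'$ are at most $\eps^2$.
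\end{lem}

\noindent{\bf Proof.} Index families by the pairs $(p,g)$ with $g\in S(p)$. The tautological family $g$ belongs to $H^1$. By Lemmas \ref{nilp} and \ref{lie}(1), its image in $H^{1/2}/H^7$ lies in the commutator subgroup. This proves (1), with $a_i,b_i\in H^{1/2}$ and $g'\in H^7$. It also provides a $2$-chain $D(g)$ of $H^{1/2}$ with $\partial D(g)=[g]-[g']$. We may take $D(1)=0$.

Now index families by the triples $(p,f,g)$ with $f,g,fg\in S(p)$, and put
$$z=[f|g]-D(f)-D(g)+D(fg).$$
For a cycle $x$, the sum of the values of $z$ over the terms of $x$ is $x$ itself. So it suffices to write $z=\partial y+z'$ with masses $O(L)$ and with the stated bounds.

Put $a=1/60$. Let ${\mathcal C}_q$ be the group of families of $q$-chains of $G$ of mass $O(L)$ whose entries, taken all together, form a tame family of order $\geq a$ supported in some $K_C$. Let ${\mathcal A}$ be the quotient of ${\mathcal C}_2$ by $\partial{\mathcal C}_3$ and by those chains whose entries have order $\geq3$. We must prove that $z$ is zero in ${\mathcal A}$.

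The boundary of $z$ is a chain of $H^7$. So $z$ defines a $2$-cycle of $G^{1/2}_C/G^7_C$ for some $C$. Its image in $H_2(Q)$ is zero, where $Q=G^a/G^6=H^a/H^6$. Indeed, a central extension of $Q$ by $\Q$ is uniquely divisible and nilpotent, so it corresponds to a central extension of Lie algebras. Its pull-back splits by Lemma \ref{lie}(2). Thus every class of $H^2(Q;\Q)$ vanishes on $z$, which suffices because $H_2(Q)$ is a $\Q$-vector space.

The cocycle $(f,g)\mapsto[f|g]\in{\mathcal A}$ defines a central extension of $H^a$ by ${\mathcal A}$. It has a section $g\mapsto\tilde g$ that is a homomorphism on $H^3$. Write ${}^g\kappa=g\kappa g^{-1}$. The elements $\tilde g\tilde\kappa\tilde g^{-1}$ and $\widetilde{{}^g\kappa}$ differ by
$$d(g,\kappa)=[g|\kappa]-[{}^g\kappa|g].$$
We claim that $d(g,\kappa)=0$ in ${\mathcal A}$ for $g\in H^a$ and $\kappa\in H^6$. Granting this, the lift of $H^6$ is a normal subgroup, and the quotient is a central extension of $Q$ by ${\mathcal A}$. So our cocycle is the sum of a cocycle pulled back from $Q$ and the coboundary of a function that vanishes on $H^6$. Both summands vanish on $z$, and the lemma follows.

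To prove the claim we use the identities
\begin{align*}
d(gh,\kappa)&=d(g,{}^h\kappa)+d(h,\kappa),\\
d(g,\kappa\kappa')&=d(g,\kappa)+d(g,\kappa')+[{}^g\kappa|{}^g\kappa']-[\kappa|\kappa'].
\end{align*}
Each holds in any group, up to the boundary of a fixed $3$-chain whose entries are words in the letters involved.

Represent the polynomial $g^t$ of Lemma \ref{nilp}, modulo order $3$, by a polynomial with tame coefficients and no constant term. Let $k=\lceil3\log_2(1/\eps)\rceil$ and $g_0=g$. For $1\leq i\leq k$, let $g_i$ be the value of this polynomial at $t=2^{-i}$. The identity $g^tg^t=g^{2t}$ holds modulo order $3$ coefficient by coefficient, and Taylor's formula is uniform for $0\leq t\leq1$. Hence
$$g_i=g_{i+1}^2r_i\qquad(0\leq i<k),$$
where the $r_i$ are tame of order $\geq3$, uniformly in $i$. The element $g_k$ also has order $\geq3$. Define
$$\kappa_0=\kappa,\qquad\kappa_{i+1}={}^{g_{i+1}r_i}\kappa_i\cdot{}^{r_i}\kappa_i .$$
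Then $\kappa_i$ is a product of $2^i\leq2\eps^{-3}$ conjugates of $\kappa$ by words of length $O(L)$ in the $g$'s and $r$'s. By (\ref{prod}) these words are uniformly tame of order $\geq a$. The conjugates are therefore uniformly tame of order $\geq6$, and by (\ref{prod}) again the $\kappa_i$ are uniformly tame of order $\geq3$.

By the two identities, $d(g_i,\kappa_i)-d(g_{i+1},\kappa_{i+1})$ is the sum of a boundary and a chain with entries of order $\geq3$, each involving a bounded number of simplices. Sum over the $k=O(L)$ values of $i$. Since $d(g_k,\kappa_k)$ has entries of order $\geq3$, this proves the claim. \qed

\noindent{\bf Proof of Proposition \ref{shrink}.} When $n=1$ we first lift the data to the extension. An element $g$ lifts to $\hat g=(g,0)$. In the cycle $x$, replace each $[f|g]$ by
$$[\hat f\,|\,\hat g]-[\widehat{fg}\,|\,(\I,\beta(f,g))].$$
The boundary of the resulting chain is $-\sum\pm[\beta(f,g)]$, a $1$-chain of the central subgroup $\R$, and $\sum\pm\beta(f,g)=0$. Order the terms so that no partial sum exceeds $\max|\beta(f,g)|$ in absolute value. The partial sums give a $2$-chain of $\R$ with this boundary and with equally small entries. Subtracting it, we obtain a cycle that projects to $x$. At the end of the construction we project back to $\diff_c(\R)$.

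Suppose, then, that $g$ or the entries of $x$ have $C^{r_0}$ norm at most $\eps$, where $r_0$ will be chosen below and $\eps$ is small. Apply Lemma \ref{step} repeatedly. At step $k\geq0$ use the parameter $(\eps_k,R_k,A^k)$, where
$$\eps_k=\eps^{2^k},\qquad R_0=1,\qquad R_{k+1}=R_k+C/\log(1/\eps_k),$$
and $A^k_r$ is the maximum of $1$ and the $C^r$ norms of the current input. For small $\eps$ all $R_k$ are at most $2$.

As long as the construction continues, we have $A^{k+1}_r\leq C_r\eps_k^{-B}A^k_r$. Since $\eps_0\cdots\eps_{k-1}\geq\eps_k$ (with $\eps_0=\eps$ in this product), it follows that $A^k_r\leq C_r^k\eps_k^{-B}A^0_r$. Moreover $C_r^k\eps_k$ is bounded in $k$, uniformly for $\eps\leq1/2$. So every element $h$ produced at step $k$ satisfies
$$\|h\|_0\leq\eps_k^{1/61},\qquad\|h\|_r\leq C_r\eps_k^{-2B-1}A^0_r .$$
By (\ref{interp}), with $c=1/62$ and a large $l$ that depends only on $B$,
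\begin{equation}\label{final}
\|h\|_r\leq C_r\,\eps_k^{\,c}\,A^0_{lr}\qquad\text{for all } r .
\end{equation}
Take $r_0=ls$, so that $A^0_{ls}=1$. If $\eps$ is small enough, (\ref{final}) gives $\|h\|_s\leq1/(2n)$. So all the chains produced are small, the next parameter lies in $\cP_s$, and the construction never stops.

Inequality (\ref{final}) gives the estimates required in both parts. At step $k$ the mass is multiplied by at most $C2^k\log(1/\eps)$, so the masses of $x_j$ and $y_j$ are $e^{O(j^2)}$. \qed

\end{document}
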